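\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Su}{\mathsf{S}}
\newcommand{\Src}{\mathrm{Src}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\PiP}[1]{\Pi^{\mathrm{P}}_{#1}}

\title{The complexity of quantified constraints with bounded alternation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\B$ be a finite structure and let $\Pi_k$-CSP$(\B)$ be its quantified constraint satisfaction problem with $k$ blocks of quantifiers. We prove that either $\Pi_{2k}$-CSP$(\B)$ is $\PiP{2k}$-complete for every $k$, or $\Pi_k$-CSP$(\B)$ is in $\PiP2$ for every $k$. The criterion is decidable and we do not assume that $\B$ has constants. When it does, the criterion is a uniform version of the $\alpha\beta$-projectivity used by Carvalho, Martin and Zhuk \cite{CMZ}. We deduce that a weak near-unanimity polymorphism puts every $\Pi_k$-CSP$(\B)$ in co-NP.

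The upper bounds come from a Helly theorem for subuniverses of powers. A special case is a gap theorem: the Helly number of the $n$th power of a finite idempotent algebra is at least $2^n$ if the algebra has a G-set as a factor, and is polynomially bounded otherwise.

We close with a six-element example which shows that the bound $\PiP2$ is attained.
\end{abstract}

\section{Introduction}

The \emph{constraint satisfaction problem} CSP$(\B)$ asks whether a sentence built from atoms by $\exists$ and $\wedge$ is true in a fixed finite structure $\B$. Bulatov \cite{Bulatov} and Zhuk \cite{ZhukCSP} proved that it is always in P or NP-complete. Allowing $\forall$ gives the \emph{quantified} problem QCSP$(\B)$, for which several further complexities occur \cite{Monsters}. There is nonetheless a dichotomy at the top of the range: Zhuk \cite{ZhukPi2} proved that QC\-SP$(\B)$ is Pspace-complete or in $\PiP2$.

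Between CSP and QCSP lie the problems $\Pi_k$-CSP$(\B)$, whose inputs have at most $k$ alternating blocks of quantifiers, the first universal. On two elements these problems are either all in P or climb the polynomial hierarchy in step with their prefixes \cite{Hemaspaandra}. On three elements this is no longer so. There are structures with a semilattice polymorphism whose QCSP is Pspace-complete \cite{BBCJK}, although every $\Pi_k$-CSP is in co-NP \cite{ChenER}. Pspace-completeness therefore does not determine the behaviour of bounded alternation, and Zhuk's dichotomy leaves that behaviour open. Its study for general finite domains goes back to Chen \cite{ChenER,Meditations}, who proved co-NP membership for several particular kinds of tractable language. We put the problem as follows.

\begin{question}\label{q:main}
Which levels of the polynomial hierarchy can the problems $\Pi_k$-CSP$(\B)$ reach? Can they rise above the second level and then stop, or rise more slowly than their prefixes? Do they stay in co-NP whenever the CSP of $\B$ with constants is tractable?
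\end{question}

Our main result answers the first two parts for all finite structures.

\begin{theorem}\label{thm:main}
Let $\B$ be a finite structure. One of the following holds.
\begin{itemize}
\item[$(i)$] $\Pi_k$-CSP$(\B)$ is in co-NP, for all $k$.
\item[$(ii)$] $\Pi_k$-CSP$(\B)$ is NP-hard and in $\PiP2$, for all $k\geq 2$.
\item[$(iii)$] $\Pi_{2k}$-CSP$(\B)$ is $\PiP{2k}$-complete, for all $k\geq 1$.
\end{itemize}
There is an algorithm which, given $\B$, names a case that holds.
\end{theorem}

The cases are exclusive unless the polynomial hierarchy collapses. With constants, the boundaries are easy to describe. Let $\alpha,\beta$ be strict subsets of the domain which together cover it. An operation $f$ is \emph{$\alpha\beta$-projective in co-ordinate $i$} if $x_i\in\alpha$ implies $f(x)\in\alpha$, and $x_i\in\beta$ implies $f(x)\in\beta$. Call a clone \emph{uniformly $\alpha\beta$-projective} if such a co-ordinate can be chosen for each of its operations, compatibly with renaming and identifying variables (see Section~\ref{sec:selectors}).

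\begin{theorem}\label{thm:constants}
Let $\B$ be a finite structure with all constants. If $\Pol(\B)$ is uniformly $\alpha\beta$-projective for some $\alpha,\beta$, then $\Pi_{2k}$-CSP$(\B)$ is $\PiP{2k}$-complete for all $k\geq1$. Otherwise, $\Pi_k$-CSP$(\B)$ is in $\PiP2$ for all $k$. If $\B$ has a weak near-unanimity polymorphism, then $\Pi_k$-CSP$(\B)$ is in co-NP for all $k$.
\end{theorem}

The last sentence answers the remaining part of Question~\ref{q:main}.

Our starting point is the method of Carvalho, Martin and Zhuk \cite{CMZ}, who turn a gap theorem in algebra \cite{ZhukGap} into a complexity dichotomy. Either the powers of an idempotent algebra have polynomial generating sets, and then polynomially many plays of the universal player suffice; or all its operations are $\alpha\beta$-projective, and then the universal player can use $\alpha\setminus\beta$ and $\beta\setminus\alpha$ as truth values. We apply this alternative to a single, coherently selected co-ordinate of each operation. If the selected co-ordinates are $\alpha\beta$-projective, then the truth values of the universal player can be passed to the existential player, and all of quantified Boolean logic follows. If no selection has this property, then polynomially many plays suffice in each block, although these plays now depend on the instance.

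The quantity that replaces the size of a generating set is a Helly number. For a finite algebra $\A$, let $h_\A(n)$ be the least $h\geq1$ such that every family of subuniverses of $\A^n$ with empty intersection has at most $h$ members with empty intersection. The simplest case of our argument gives the following.

\begin{theorem}\label{thm:gap}
Let $\A$ be a finite idempotent algebra. If $\A$ has a G-set as a factor, then $h_\A(n)\geq 2^n$. Otherwise, $h_\A(n)$ is bounded by a polynomial in $n$.
\end{theorem}

\subsection{Structures without constants}

For the CSP one may pass to a core and name its elements. For quantified problems this can change the complexity, because universal variables range over the whole domain. We use two substitutes. First, outermost universal variables serve as names for elements, at the cost of passing to a power $\B^+$ of $\B$. Second, we sort polymorphisms by their action on the diagonal. Hardness needs a gadget for every possible diagonal, while a single diagonal without a gadget will give the upper bound.

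\medskip
\noindent\textbf{Nota Bene}. Signatures are finite and reductions are polynomial-time many-one. The infinite languages $\Inv(\A)$ of \cite{CMZ} appear only in a remark in Section~\ref{sec:constants}.

\subsection{Related work}

The closest earlier classification is the three-element theorem of \cite{CMZ}, which divides the problems $\Pi_k$-CSP$(\Inv(\A))$, for idempotent $\A$, into those in NP, those that are co-NP-complete and those that become $\PiP2$-hard. It does not address the higher levels. Chen \cite{ChenPGP} showed that polynomial generating sets give NP membership at bounded alternation. For equality languages on an infinite domain, bounded alternation is classified in \cite{Equality}. Certifying falsity by polynomially many plays is also the route to $\PiP2$ in \cite{ZhukPi2}, under the hypothesis that the QCSP is not Pspace-hard. We do not use that theorem.

Several of our tools are borrowed. The use of powers to simulate constants comes from \cite{CMM,ZhukPGP}. Our selectors are the minor-preserving maps to projections of \cite{BOP}, and our hardness proof adapts the reduction through tables of polymorphisms in \cite{BBKO}. The case division in Appendix~A follows Zhuk's strong subalgebras \cite{ZhukStrong}, and its two preparatory lemmas are variants of arguments of Barto and Kozik \cite{BK}, which we prove in the form we need. Adding constraints until a short summary of a relation stabilises is close to Chen's use of fingerprints \cite{ChenER}.

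\section{Preliminaries}

Structures $\B,\C$ have finite non-empty domains $B,C$, and their signatures may contain constant symbols. A \emph{pH-formula} is built from atoms, including equalities, using $\wedge$, $\exists$ and $\forall$. We read a prenex sentence as the usual game between an existential player (she) and a universal player (he). We use two standard facts, both proved by induction on the formula. A pH-formula holds in a direct product iff it holds in every factor. A relation defined by a pH-formula is preserved by every surjective polymorphism \cite{BBCJK}.

We write $\Pol(\B)$ for the clone of polymorphisms of $\B$. Operations act on tuples co-ordinatewise. An operation is \emph{idempotent} if $f(x,\ldots,x)=x$. A \emph{weak near-unanimity} operation (WNU) is an idempotent operation $w$, of arity at least $2$, with $w(y,x,\ldots,x)=\cdots=w(x,\ldots,x,y)$. An idempotent algebra has a \emph{G-set as a factor} if some subalgebra maps homomorphically onto a two-element algebra all of whose operations are projections. A finite idempotent algebra without such a factor has a WNU term operation \cite{BJ,MM}.

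\begin{theorem}[\cite{Bulatov,ZhukCSP}]\label{thm:csp}
If the core of $\B$ has a WNU polymorphism, then CSP$(\B)$ is in P. Otherwise it is NP-complete.
\end{theorem}

The condition in this theorem is decidable \cite{Siggers}. For a map $g:B\to B$, let $\B_g$ be the expansion of $\B$ by a new constant symbol for each $a\in B$, interpreted as $g(a)$. Put
\[ \B^+:=\prod_{g:B\to B}\B_g. \]
A pH-sentence holds in $\B^+$ iff it holds in $\B$ once the new constants are replaced by outermost universal variables. Hence $\Pi_{2k}$-CSP$(\B^+)$ reduces to $\Pi_{2k}$-CSP$(\B)$, and CSP$(\B^+)$ reduces to $\Pi_2$-CSP$(\B)$.

\subsection{Minors, selectors and sources}\label{sec:selectors}

The co-ordinates of an operation may form any finite non-empty set. For $f:C^I\to C$ and $\pi:I\to K$, the \emph{minor} $f^\pi:C^K\to C$ is given by $f^\pi(a)=f(a\circ\pi)$. The \emph{diagonal} of $f$ is its unary minor. For $g:C^K\to C$, the \emph{star composition} $f*g$ has co-ordinates $I\times K$ and is obtained by substituting into each argument of $f$ a copy of $g$ on fresh variables.

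A \emph{selector} on a minor-closed set of operations assigns to each member $f$ one of its co-ordinates $\xi(f)$, in such a way that
\[ \xi(f^\pi)=\pi(\xi(f)) \quad\text{for all $\pi$.}\]
A selector of an algebra is a selector on its term operations. A clone is uniformly $\alpha\beta$-projective if it has a selector $\xi$ such that each $f$ is $\alpha\beta$-projective in co-ordinate $\xi(f)$. A clone containing a WNU has no selector, since the common binary minor of the WNU would have to select both its variables. If $f$ and $g$ are idempotent, they are the minors of $f*g$ along the two projections of $I\times K$, and so
\begin{equation}\label{eq:star}
\xi(f*g)=(\xi(f),\xi(g)).
\end{equation}

For a structure $\C$, let $\Su=\Su(\C)$ consist of all minors of surjective polymorphisms of $\C$. This is a clone, since a composition of surjective operations on disjoint sets of variables is surjective. It preserves every pH-definable relation. For unary $e\in\Su$, let $\Su_e$ be the minor-closed set of members of $\Su$ with diagonal $e$.

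Let $\xi$ be a selector on $\Su_e$ and let $u\in C^m$. A \emph{source} of $u$ is a tuple which occupies the selected co-ordinate in some derivation of $u$. That is,
\[ \Src_\xi(u):=\{\,v_{\xi(f)} : f\in\Su_e,\ v_i\in C^m,\ f((v_i)_i)=u\,\}. \]
This set is non-empty, because $\Su_e$ contains a surjective operation. We say that $\xi$ \emph{separates} if $\Src_\xi(u^0)\cap\Src_\xi(u^1)=\emptyset$ for some $m$ and some $u^0,u^1\in C^m$. Finally, $\C$ is \emph{separating} if, for every unary $e\in\Su$, some selector on $\Su_e$ separates.

\section{The alternation dichotomy}

We will show that case $(iii)$ of Theorem~\ref{thm:main} holds if $\B^+$ is separating, and that one of the other cases holds if it is not.

\subsection{$\PiP2$-membership}

The upper bound rests on the following Helly theorem, which is proved in Appendix~A.

\begin{theorem}\label{thm:helly}
For every finite idempotent algebra $\A$ there is a polynomial $p$ with the following property. Let $G$ be a subuniverse of $\A^n$ and let $\F$ be a non-empty family of subuniverses of $G$. Suppose that, for every selector $\xi$ of $\A$, there is a binary term operation $t$ with $\xi(t)=1$ and $t(G,F)\subseteq F$ for all $F\in\F$. If $\bigcap\F=\emptyset$, then some $p(n)$ or fewer members of $\F$ have empty intersection.
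\end{theorem}

We wish to apply it to the \emph{fibres} $R_b:=\{x:(x,b)\in R\}$ of a relation $R\subseteq C^n\times C^m$, where $n,m\geq1$. Without idempotency, fibres need not be subuniverses. We therefore put
\[ R^*_b:=\bigcap_{g:C\to C}R_{g(b)},\qquad R^*_=:=\bigcap_{c\in C}R_{(c,\ldots,c)}. \]
Note that $R^*_=$ is $R^*_b$ for any constant tuple $b$.

\begin{lemma}\label{lem:closed}
If $\Su$ preserves $R$, then it preserves every $R^*_b$.
\end{lemma}
\begin{proof}
It is enough to consider a surjective polymorphism $f$. Choose maps $g_i:C\to C$ with $f((g_i(a))_i)=a$ for all $a$. Let $x_i\in R^*_b$ and let $g:C\to C$. Then $x_i\in R_{g_ig(b)}$ for each $i$, whence $f((x_i)_i)\in R_{g(b)}$.
\end{proof}

\begin{lemma}\label{lem:absorb}
Suppose $\C$ is not separating. Then there are a unary $\varepsilon\in\Su$ and an idempotent algebra $\A$ on $A=\varepsilon(C)$, whose term operations are restrictions of members of $\Su$, with the following property. For every selector $\xi$ of $\A$ there is a binary term operation $t$ with $\xi(t)=1$ such that, for every $R$ preserved by $\Su$ and every $b$,
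\[ t(R^*_=\cap A^n,\ R^*_b\cap A^n)\subseteq R^*_b. \]
\end{lemma}
\begin{proof}
Take a unary $e\in\Su$ such that no selector on $\Su_e$ separates. Choose $N\geq1$ so that $\varepsilon:=e^N$ satisfies $\varepsilon^2=\varepsilon$. On $A:=\varepsilon(C)$, the map $e$ restricts to a permutation $\sigma$ with $\sigma^N=\mathrm{id}$. Let the operations of $\A$ be all idempotent operations on $A$ that are restrictions of members of $\Su$. They form a clone.

Let $\xi$ be a selector of $\A$. For $f\in\Su_e$ and $j\geq0$, define an operation on $A$ by
\[ f^{[j]}((x_i)_i):=\sigma^j\varepsilon f\bigl((\sigma^{-j-1}x_i)_i\bigr). \]
It is idempotent, so it belongs to $\A$. The map $f\mapsto f^{[j]}$ commutes with minors, and therefore $\xi_j(f):=\xi(f^{[j]})$ is a selector on $\Su_e$. By the choice of $e$, any two tuples of equal length have a common $\xi_j$-source.

Let $U_0$ be the set of all tuples over $C$ of length $|C|^2$. Given $U_j$, choose a set $U_{j+1}$ containing a $\xi_j$-source of each member of $U_j$, with $|U_{j+1}|\leq\max(1,|U_j|-1)$. For a sufficiently large multiple $L$ of $N$, we have $U_L=\{v\}$. Some $c\in C$ occurs in at least $|C|$ positions of $v$. Index $|C|$ of these positions by $C$, and take a tuple in $U_0$ whose entry in position $a$ is $a$. Follow its sources through $U_1,\ldots,U_L$ and keep only the chosen positions. We obtain maps $\gamma_0,\ldots,\gamma_L:C\to C$, where $\gamma_0$ is the identity and $\gamma_L$ is constantly $c$. For $j<L$ we also obtain $f_j\in\Su_e$ and maps $\gamma_{j,i}:C\to C$ such that
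\begin{equation}\label{eq:chain}
\gamma_j=f_j((\gamma_{j,i})_i)\quad\text{and}\quad \gamma_{j,i_j}=\gamma_{j+1},\qquad\text{where } i_j:=\xi_j(f_j).
\end{equation}

The operation $f:=f_0*\cdots*f_{L-1}$ has diagonal $e^L=\varepsilon$, so the restriction $f'$ of $\varepsilon f$ to $A$ belongs to $\A$. Its co-ordinates are sequences, with one entry for each $f_j$. Its minor along the map which extracts the entry for $f_j$ is $\varepsilon e^jf_j((e^{L-1-j}x_i)_i)$, and on $A$ this is $f_j^{[j]}$. It follows that $\xi(f')=(i_0,\ldots,i_{L-1})$. Let $t(x,y)$ be the minor of $f'$ with $x$ in this co-ordinate and $y$ in all others. Then $\xi(t)=1$.

Now let $x\in R^*_=\cap A^n$ and $y\in R^*_b\cap A^n$. Put $x_L:=x$, and let $x_j$ be the value of $f_j$ with $x_{j+1}$ in co-ordinate $i_j$ and $e^{L-1-j}(y)$ elsewhere. Then $t(x,y)=\varepsilon(x_0)$. Fix $g:C\to C$. We claim that $x_j\in R_{\gamma_jg(b)}$ for every $j$. For $j=L$ this holds because $\gamma_L$ is constant. By Lemma~\ref{lem:closed}, the tuple $e^{L-1-j}(y)$ lies in $R^*_b$, hence in every $R_{\gamma_{j,i}g(b)}$. So (\ref{eq:chain}) carries the claim from $j+1$ to $j$. As $g$ was arbitrary, $x_0\in R^*_b$, and then $\varepsilon(x_0)\in R^*_b$.
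\end{proof}

\begin{proposition}\label{prop:fibres}
Suppose $\C$ is not separating. There is a polynomial $p$ such that, if $R\subseteq C^n\times C^m$ is pH-definable in $\C$ and $\bigcap_bR_b=\emptyset$, then some $p(n)$ or fewer fibres of $R$ have empty intersection.
\end{proposition}
\begin{proof}
Take $\varepsilon$ and $\A$ from Lemma~\ref{lem:absorb}. By the two preceding lemmas, Theorem~\ref{thm:helly} applies to $G:=R^*_=\cap A^n$ and the family of all $R^*_b\cap G$. It yields a set $Y$, of size polynomial in $n$, such that $R^*_=\cap\bigcap_{b\in Y}R^*_b$ misses $A^n$. This intersection is preserved by $\varepsilon$, so it is empty. It is an intersection of at most $|C|^{|C|}(|Y|+1)$ fibres.
\end{proof}

We next allow elements of $B$ to appear in formulas as parameters. For $g:B\to B$, let $\theta^g$ be obtained from $\theta$ by applying $g$ to each parameter.

\begin{lemma}\label{lem:block}
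Suppose that $\B^+$ is not separating, or that $\B$ has all constants and is not separating. There is a polynomial $p$ with the following property. If $\theta(x,y)$ is a pH-formula with parameters, $x$ is a tuple of $n$ variables, and $\exists x\forall y\,\theta$ is false in $\B$, then
$\exists x\bigwedge_{b\in Y}\theta^g(x,b)$
is false in $\B$ for some $g:B\to B$ and some set $Y$ of at most $p(n)$ tuples.
\end{lemma}
\begin{proof}
Under the second hypothesis this is Proposition~\ref{prop:fibres}, with $g$ the identity. Under the first, read the parameters as the new constants of $\B^+$. The sentence fails in the factor $\B_{\mathrm{id}}$, so it fails in $\B^+$. By Proposition~\ref{prop:fibres}, it remains false there when $y$ is restricted to some $p(n)$ or fewer tuples. The restricted sentence fails in some factor $\B_g$. Let $Y$ consist of the components of the chosen tuples in that factor.
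\end{proof}

\begin{theorem}\label{thm:easy}
Let $\C=\B^+$, or let $\C=\B$ where $\B$ has all constants. If $\C$ is not separating, then $\Pi_k$-CSP$(\B)$ is in $\PiP2$ for all $k$. If, in addition, CSP$(\C)$ is in P, then $\Pi_k$-CSP$(\B)$ is in co-NP for all $k$.
\end{theorem}
\begin{proof}
By adding dummy variables, we may write the input as
\[ \phi=\exists x_0\forall y_1\exists x_1\cdots\forall y_k\exists x_k\ \psi, \]
where the $x_i,y_i$ are non-empty tuples. Let $\ell$ be its length. Consider a finite rooted tree with all leaves at depth $d\leq k$. Give each node at depth $i$ its own copy of $x_i$ and, if $i\geq1$, label it with a value for $y_i$. Siblings may have equal labels. For each leaf, substitute the labels and copies along its branch into $\forall y_{d+1}\cdots\exists x_k\,\psi$. Call the existential closure of the conjunction of these formulas an \emph{expansion of depth $d$}. If $\phi$ is true then so is every expansion, as we see by following a winning strategy down the tree.

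Suppose $\phi$ is false. We construct a false expansion of each depth $d$, with $s_d$ nodes, starting from $\phi$ itself at depth $0$. Since $\forall$ distributes over $\wedge$, a false expansion of depth $d<k$ is equivalent to
\[ \exists x\,\forall y_{d+1}\bigwedge_{w\text{ a leaf}}\theta_w(x,y_{d+1}), \]
where $x$ lists at most $s_d\ell$ variables, $\theta_w$ begins with $\exists x_{d+1}$, and the parameters are the entries of the labels. Take $g$ and $Y$ from Lemma~\ref{lem:block}. Apply $g$ to the existing labels and give each leaf one child for each member of $Y$. The resulting expansion is false. Taking $p$ monotone, we have $s_{d+1}\leq s_d(1+p(s_d\ell))$, so $s_k$ is polynomial in $\ell$ for fixed $k$.

Thus $\phi$ is true iff all its expansions of depth $k$, up to a fixed polynomial size, are true. These are existential sentences, so the problem is in $\PiP2$. Moreover, they may be evaluated as instances of CSP$(\C)$. When $\C=\B^+$, this is because truth in $\B^+$ means truth in $\B$ after each relabelling by a map $g$, and a relabelled expansion is again an expansion. The second assertion follows.
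\end{proof}

\subsection{$\PiP{2k}$-hardness}

Fix $\C$, let $J$ be the set of maps $C\to C$, and take variables $z_a$ for $a\in C$. A \emph{table on $I$} is a family of variables $T[v]$, for $v\in C^{I\times J}$, together with the atoms asserting that $T$ is a polymorphism of $\C$ and the atoms
\[ T[(i,g)\mapsto g(a)]=z_a\qquad(a\in C). \]
The \emph{operation} of the table is the minor $t$ of $T$ along $I\times J\to I$. Each value of $t$ is thus one of the variables of the table. Tables have two properties.
\begin{itemize}
\item[(T1)] For any values of the $z_a$ and any $i\in I$, the atoms can be satisfied with $t$ the projection to $i$. Indeed, let $T$ be the projection to $(i,g)$, where $g(a)=z_a$.
\item[(T2)] If $z_a=a$ for all $a$ and the atoms hold, then $T$ is surjective, so $t\in\Su$.
\end{itemize}

\begin{theorem}\label{thm:hard}
If $\C$ is separating, then $\Pi_{2k}$-CSP$(\C)$ is $\PiP{2k}$-complete for all $k\geq1$.
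\end{theorem}
\begin{proof}
Membership is clear. For each unary $e\in\Su$, fix a selector $\xi_e$ on $\Su_e$ and tuples $u^0_e,u^1_e\in V_e:=C^{m_e}$ with no common source. Fix $\chi_e:V_e\to\{0,1\}$ with value $b$ on $\Src_{\xi_e}(u^b_e)$, for $b=0,1$. Since sources exist, $\chi_e$ is surjective.

We reduce from the truth of quantified 3-CNF sentences $\Phi$ with prefix $\Pi_{2k}$, which is $\PiP{2k}$-complete \cite{Wrathall}. Our sentence $\Psi$ contains a table on a singleton, with operation $t_0$. For each unary $e\in\Su$ it also contains the following.
\begin{itemize}
\item For each variable $v$ of $\Phi$, a table on $V_e$ with operation $t_{e,v}$, and equalities stating that the diagonal of $t_{e,v}$ is $t_0$.
\item For each universal $v$, a tuple $y_{e,v}$ of $m_e$ universal variables, and the $m_e$ equalities $y_{e,v}=t_{e,v}((w)_{w\in V_e})$.
\item For each clause $\kappa$, a table whose index set consists of the maps $s$ from the variables of $\kappa$ to $V_e$ for which $\chi_e\circ s$ satisfies $\kappa$. Call its operation $t_{e,\kappa}$. For each $v$ in $\kappa$ we add equalities stating that $t_{e,v}$ is the minor of $t_{e,\kappa}$ along $s\mapsto s(v)$.
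\end{itemize}
The variables $z_a$, which all tables share, go in the first universal block, and $y_{e,v}$ goes in the block corresponding to $v$. All table variables are existential. The table of $t_0$ goes in the first existential block and the clause tables in the last. The table of $t_{e,v}$ goes in the block of $v$ if $v$ is existential, and in the following block if $v$ is universal. Tables have bounded size, so $\Psi$ is a $\Pi_{2k}$-sentence computable in polynomial time.

($\Phi$ true implies $\C\models\Psi$.) The existential player fills every table with a projection, as in (T1). For each $e$ she runs a separate play of her winning strategy for $\Phi$. When $y_{e,v}$ receives the value $w$, she reads $v$ as $\chi_e(w)$ and makes $t_{e,v}$ the projection to $w$. When her strategy sets $v$ to $b$, she makes $t_{e,v}$ the projection to some $w$ with $\chi_e(w)=b$. On the variables of a clause $\kappa$, these choices form an index $s$ of its table, and she makes $t_{e,\kappa}$ the projection to $s$. All atoms hold.

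($\Phi$ false implies $\C\not\models\Psi$.) The universal player sets $z_a=a$ and follows his winning strategy for $\Phi$. In the first block, where that strategy sets $v$ to $b$, he sets $y_{e,v}=u^b_e$ for every $e$. Suppose the existential player never violates an atom. By (T2), her first move makes $t_0$ some unary $e\in\Su$. From now on he attends only to this $e$. Each $t_{e,v}$, once played, belongs to $\Su_e$, and he reads it as the truth value $\chi_e(\xi_e(t_{e,v}))$. Whenever his strategy sets $v$ to $b$, he plays $y_{e,v}=u^b_e$. The equalities then make $\xi_e(t_{e,v})$ a source of $u^b_e$, so $v$ is indeed read as $b$.

The values read therefore falsify some clause $\kappa$. But $t_{e,\kappa}\in\Su_e$, and its selected co-ordinate $s$ satisfies $s(v)=\xi_e(t_{e,v})$ for each $v$ in $\kappa$. By the definition of the index set, the values read satisfy $\kappa$. This is a contradiction.
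\end{proof}

With no bound on the prefix, the same reduction shows that QCSP$(\C)$ is Pspace-complete.

\subsection{The question of decidability}

\begin{proposition}\label{prop:decide}
It is decidable whether a given structure $\C$ is separating.
\end{proposition}
\begin{proof}
First, (T2) has a converse. Let $t=f^\pi$ with $f$ a surjective polymorphism, and choose $g_i\in J$ with $f((g_i(a))_i)=a$ for all $a$. The minor of $f$ along $i\mapsto(\pi(i),g_i)$ fills a table with $z_a=a$ and operation $t$. So we can list the members of $\Su$ of any given arity.

Second, a choice $\xi$ of co-ordinates for the members of $\Su_e$ of arity at most $3$, compatible with the minors among them, extends uniquely to a selector. Given $f$ with co-ordinates $I$, call $Z\subseteq I$ large if $\xi$ selects $x$ in the binary minor with $x$ on $Z$ and $y$ elsewhere. Exactly one part is large in every partition of $I$ into three possibly empty parts. The large sets therefore form an ultrafilter, and we must take $\xi(f)$ to be its generating point. This choice respects minors. So we can list the selectors and evaluate each of them.

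Third, if $u^0,u^1$ have no common source, this remains so after deleting repetitions among the pairs $(u^0_l,u^1_l)$, since a common source of the shorter tuples could be lengthened by repeating entries. Thus lengths $m\leq|C|^2$ suffice. Finally, by identifying co-ordinates that carry equal tuples, we can compute $\Src_\xi(u)$ from the operations of arity at most $|C|^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\B^+$ is separating, then $(iii)$ follows from Theorem~\ref{thm:hard} and the reduction from $\B^+$ to $\B$. Otherwise Theorem~\ref{thm:easy} applies. By Theorem~\ref{thm:csp}, either CSP$(\B^+)$ is in P, which gives $(i)$, or it is NP-complete, which gives $(ii)$. The algebraic conditions behind both case distinctions are decidable.
\end{proof}

\section{Constants, $\alpha\beta$-projectivity and Helly numbers}\label{sec:constants}

If $\B$ has all constants, then every polymorphism is idempotent. Thus $\Su(\B)=\Pol(\B)$ and the identity is the only diagonal.

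\begin{lemma}\label{lem:alphabeta}
Let $\B$ have all constants. A selector $\xi$ on $\Pol(\B)$ separates iff there are strict subsets $\alpha,\beta$ covering $B$ such that every polymorphism $f$ is $\alpha\beta$-projective in co-ordinate $\xi(f)$.
\end{lemma}
\begin{proof}
(Backwards.) Take $u^0\notin\alpha$ and $u^1\notin\beta$. A common source would lie in neither $\alpha$ nor $\beta$.

(Forwards.) Write $u\preceq v$ if $v$ is a source of $u$. This relation is reflexive. It is transitive by (\ref{eq:star}), since idempotency lets the unselected copies of $g$ in $f*g$ take any values we wish. Idempotency also shows that replacing one entry $a$ of a tuple by some $a'\succeq a$ gives a source of that tuple. If $B$ had an element $c$ above all others, then $(c,\ldots,c)$ would be a source of every tuple, and $\xi$ would not separate. So take a maximal element $c$ of the quasi-order on $B$, and put
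\[ \alpha:=\{a:a\preceq c\},\qquad \beta:=\{a:c\not\preceq a\}. \]
Both sets are strict, and they cover $B$ by maximality. Both are closed downwards, which is the required projectivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constants}]
Combine Lemma~\ref{lem:alphabeta} with Theorems~\ref{thm:easy} and~\ref{thm:hard}. If $\B$ has a WNU polymorphism, then $\Pol(\B)$ has no selector and CSP$(\B)$ is in P, so Theorem~\ref{thm:easy} gives co-NP.
\end{proof}

The first two assertions of Theorem~\ref{thm:constants} also hold for $\Inv(\A)$, where $\A$ is idempotent and relations are given by quantifier-free formulas as in \cite{CMZ}. The upper bound uses only that atoms can be evaluated in polynomial time. In the reduction, the assertion that $T$ is a polymorphism becomes a single invariant relation of bounded arity.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
If $\A$ has no G-set as a factor, then it has a WNU and hence no selector. Theorem~\ref{thm:helly} then applies to every family, with $G=A^n$. Otherwise, let $\eta$ map a subalgebra $D$ onto the algebra of projections on $\{0,1\}$. For $w\in\{0,1\}^n$, the set $\{x\in D^n:\eta(x)\neq w\}$ is a subuniverse. These $2^n$ sets have no common point, while any $2^n-1$ of them do.
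\end{proof}

The co-NP bound extends to Chen's \emph{existentially restricted} sentences \cite{ChenER}. Here each conjunct has the form $(y_1=a_1\wedge\cdots\wedge y_r=a_r)\rightarrow R(x)$, where the $y_i$ are universal, the variables in $x$ are existential, and $R$ is a relation of $\B$.

\begin{corollary}
If the core of $\B$ has a WNU polymorphism, then for every $k$ the truth of existentially restricted $\Pi_k$-sentences over $\B$ is in co-NP.
\end{corollary}
\begin{proof}
By applying a retraction, we may let the existential variables range over the core. Repeat the proof of Theorem~\ref{thm:easy}. Once $y_{d+1}$ is fixed and the later universal quantifiers are expanded into conjunctions, all premises are decided. Each fibre is therefore preserved by the WNU. Theorem~\ref{thm:helly} now gives the conclusion of Lemma~\ref{lem:block}, with $g$ the identity. Expansions of depth $k$ are instances of CSP$(\B)$, which is in P.
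\end{proof}

\section{A six-element vignette}

Zhuk \cite{ZhukPi2} gave a six-element language whose QCSP is $\PiP2$-complete. We give an example in the same spirit, for which our criterion can be checked by hand. Let $\B$ have domain $\{0,1,\top,p_0,p_1,c\}$, all constants, and the relations
\begin{align*}
N&:=\{(\top,\top,\top)\}\cup\bigl(\{0,1\}^3\setminus\{(0,0,0),(1,1,1)\}\bigr),\\
Z&:=\bigl(B\times\{0,1,\top\}\bigr)\setminus\{(p_0,1),(p_1,0),(c,0),(c,1)\},\\
W&:=\{(y,s,s')\in B\times\{0,1,\top\}^2 : (y\in\{p_0,p_1\}\wedge s\neq\top)\rightarrow s'\neq\top\}.
\end{align*}

\begin{proposition}
$\Pol(\B)$ is not uniformly $\alpha\beta$-projective for any $\alpha,\beta$, and $\Pi_k$-CSP$(\B)$ is $\PiP2$-complete for all $k\geq2$.
\end{proposition}
\begin{proof}
Define idempotent operations
\[
g(u,v):=\begin{cases}u&\text{if $u=v$ or $u,v\in\{0,1\}$,}\\ \top&\text{otherwise,}\end{cases}
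\qquad
f(u,v):=\begin{cases}v&\text{if $u=c$,}\\ v&\text{if $u=\top$ and $v\in\{0,1\}$,}\\ g(u,v)&\text{otherwise.}\end{cases}
\]
Applied to two tuples of $N$, each returns one of them. The operation $g$ takes a value in $\{p_0,p_1,c\}$ only on equal arguments, and a value in $\{0,1\}$ only on arguments from $\{0,1\}$. Hence it preserves $Z$ and $W$. If $f(u,v)\in\{p_0,p_1,c\}$, then $f(u,v)=v$ and $u\in\{v,c\}$. On $\{0,1,\top\}$, the value $f(u,v)$ is $\top$ iff $v=\top$, and otherwise it is the first argument different from $\top$. Hence $f$ also preserves $Z$ and $W$.

We have $f(g(u,v),g(v,u))=g(u,v)$. By (\ref{eq:star}), a selector with $\xi(f)=2$ would satisfy $\xi(g)=3-\xi(g)$. So every selector has $\xi(f)=1$. Since $f(c,B)=B$, the operation $f$ is not $\alpha\beta$-projective in that co-ordinate. Membership in $\PiP2$ follows from Theorem~\ref{thm:constants}.

For hardness, take a $\Pi_2$-instance of monotone not-all-equal 3-satisfiability, a $\PiP2$-complete problem \cite{Hemaspaandra}, with universal variables $x_1,\ldots,x_m$. Quantify new variables $y_1,\ldots,y_m$ universally, and then all old variables and new variables $s_0,\ldots,s_m$ existentially. Impose $N$ on each clause, $s_0=0$, the atoms $Z(y_i,x_i)$ and $W(y_i,s_{i-1},s_i)$ for each $i$, and $W(p_0,s_m,x)$ for each old variable $x$. If some $y_i\notin\{p_0,p_1\}$, the existential player sets $s_j=0$ for $j<i$ and everything else to $\top$. Otherwise all old variables must be Boolean, $y_i=p_b$ forces $x_i=b$, and she faces the original instance.
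\end{proof}

\section{Discussion}

Above $\PiP2$, the complexity of bounded alternation is now determined for every finite structure. Together with \cite{ZhukPi2}, and assuming that the polynomial hierarchy does not collapse, Theorem~\ref{thm:main} divides finite structures into three kinds. For the first, even the full QCSP is in $\PiP2$. For the second, the QCSP is Pspace-complete but every bounded fragment is in $\PiP2$. For the third, each pair of quantifier blocks adds two levels of the hierarchy.

We have not determined the exact complexities within cases $(i)$ and $(ii)$. Nor have we tried to optimise our polynomials. The degree in Theorem~\ref{thm:helly} depends on the algebra, and the degree in Theorem~\ref{thm:easy} grows exponentially with $k$. We do not know whether the former can be an absolute constant, or the latter linear in $k$.

\section*{Appendix A: A Helly theorem for subuniverses of powers}

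All algebras in this appendix are finite and idempotent. A non-empty subuniverse $X$ of $D$ \emph{absorbs} $D$ if some term operation takes its value in $X$ whenever all its arguments are in $D$ and at most one is outside $X$. We call $D$ \emph{absorption-free} if only $D$ absorbs $D$. A co-ordinate $i$ of a term operation $t$ \emph{closes} $X\subseteq D$ if $t(a)\in X$ for all tuples $a$ over $D$ with $a_i\in X$. A non-empty set $X\subsetneq D$ is \emph{projective} if every term operation has a co-ordinate that closes it. Such a set is a subuniverse. Finally, $t$ is \emph{transitive} on $D$ if $t(D,\ldots,D,a,D,\ldots,D)=D$ for every $a\in D$ in every position.

\subsection*{A.1 Algebras without absorbing or projective subuniverses}

\begin{lemma}\label{lem:transitive}
If $D$ has no projective subset, then it has a transitive term operation.
\end{lemma}
\begin{proof}
A \emph{translation} of an operation at $i$ is a unary map obtained by fixing all other arguments in $D$. By idempotency, each element is fixed by some translation at $i$, and the translations of $f*g$ at $(i,j)$ are exactly the composites of a translation of $f$ at $i$ with one of $g$ at $j$. Consequently, if $(i,j)$ closes $X$ for $f*g$, then $i$ closes $X$ for $f$ and $j$ closes $X$ for $g$.

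For each non-empty $X\subsetneq D$ choose a term operation with no co-ordinate closing $X$, and let $f$ be the star composition of them all. No co-ordinate of $f$ closes any such $X$. So, for each co-ordinate $i$, any element can be sent to any other by fewer than $|D|$ translations at $i$. Let $f$ have arity $r$ and let $t$ be the star composition of $r|D|$ copies of $f$. Each co-ordinate of $t$ is a sequence in which some $i$ occurs at least $|D|$ times. Use those factors to move from one given element to another, and the remaining factors to stand still.
\end{proof}

\begin{lemma}\label{lem:powers}
Let $E$ be simple and absorption-free, with a transitive term operation. Then every subdirect subalgebra of $E^m$ is isomorphic to $E^d$ for some $d\leq m$.
\end{lemma}
\begin{proof}
We make four observations. In $(b)$ and $(c)$, $P$ is isomorphic to a power of $E$ and $\rho$ is a subdirect subuniverse of $P\times E$, viewed as a bipartite graph.

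$(a)$ \emph{Powers of $E$ are absorption-free.} If $X$ absorbs $E^d\times E$, then its projection absorbs $E^d$ and, by idempotency, its non-empty fibres absorb $E$. Use induction on $d$.

$(b)$ \emph{If some element of $P$ is adjacent to all of $E$, then $\rho=P\times E$.} Such elements form a subuniverse $X$. Apply the transitive operation to elements of $P$ of which at most one is outside $X$. The exceptional element has a neighbour, and the others are adjacent to everything, so the value is adjacent to everything. Thus $X$ absorbs $P$, and $X=P$ by $(a)$.

$(c)$ \emph{If every two elements of $E$ have a common neighbour, then $\rho=P\times E$.} Otherwise, by $(b)$, there is a smallest set $\{a_1,\ldots,a_s\}\subseteq E$ without a common neighbour, and $s\geq3$. Let $\rho'$ consist of the pairs $(x,y)$ for which $x,y,a_3,\ldots,a_s$ have a common neighbour. By idempotency this is a subuniverse of $E^2$. By minimality it is reflexive and contains $\{a_3\}\times E$. So $\rho'=E^2$ by $(b)$, although $(a_1,a_2)\notin\rho'$.

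$(d)$ \emph{A reflexive symmetric subuniverse $\lambda$ of $E^2$ is the equality relation or $E^2$.} Suppose it is neither. Its transitive closure is a congruence, hence $E^2$. Let $\rho$ be the last relational power of $\lambda$ different from $E^2$. Then $\rho\circ\rho=E^2$, so $(c)$ applies to $\rho$ and gives a contradiction.

We now argue by induction on $m$, the cases $m\leq1$ being trivial. View a subdirect $R\leq E^m$ as a subuniverse of $P\times E$, where $P$ is its projection to the first $m-1$ co-ordinates. Apply $(d)$ to the relation of having a common neighbour. If this is equality, then $R\cong P$. Otherwise $R=P\times E$ by $(c)$.
\end{proof}

\subsection*{A.2 Shrinking the projections}

The point of the following proof is that one round deals with all co-ordinates having a given projection. The number of rounds is then independent of $n$.

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
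List the subuniverses of $\A$ with at least two elements as $D_1,\ldots,D_s$, in order of non-increasing size. For each one that is not absorption-free, fix a proper absorbing subuniverse and a witnessing term operation. By adding dummy variables, let all these operations have the same arity $r\geq2$. Put
\[ M:=1+((n+1)|A|)^r,\qquad p(n):=M^s. \]
Call a non-empty subuniverse $H\subseteq G$ \emph{$q$-good} if it meets every intersection of at most $q$ members of $\F$. Write $H_j$ for its projection to co-ordinate $j$. We will prove the following for all $q\geq1$ and $D\in\{D_1,\ldots,D_s\}$.

\medskip
\noindent\textbf{Claim}. \emph{If $H$ is $Mq$-good and no $H_j$ properly contains $D$, then there is a $q$-good $H'\subseteq H$ such that no $H'_j$ contains $D$.}
\medskip

The theorem follows. Indeed, if every $p(n)$ or fewer members of $\F$ have a common point, then $G$ is $M^s$-good. Apply the Claim to $D_1,\ldots,D_s$ in turn. Its hypothesis holds each time, because the subuniverses properly containing $D_i$ come earlier in the list. We end with a $1$-good set all of whose projections are singletons. Its one point lies in $\bigcap\F$.

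To prove the Claim, put $K(H):=\{j:H_j=D\}$. This set can only shrink when $H$ does, and only its co-ordinates need attention. In two of the three cases below we define a \emph{profile} of a subuniverse, which can change at most $M-1$ times along a descending chain of non-empty subuniverses of $H$. We then \emph{stabilise} $H$: as long as intersecting with some $q$ or fewer members of $\F$ changes the profile, we perform that intersection. After $i<M$ steps the set is $(M-i)q$-good, so the next intersection is non-empty. The process therefore stops within $M-1$ steps. We keep the name $H$ for the result. It is $q$-good, and intersecting it with at most $q$ members of $\F$ leaves its profile unchanged.

(Case 1: $D$ has a proper absorbing subuniverse $X$, the one fixed above.) Let the profile be the list of projections to all $r$-tuples of co-ordinates. It can change at most $(n|A|)^r$ times. Stabilise $H$. Choose an inclusion-maximal $I\subseteq K(H)$ for which
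\begin{equation}\label{eq:restrict}
H':=\{x\in H: x_j\in X\text{ for all } j\in I\}
\end{equation}
is non-empty. Then $H'_j\subseteq X$ for $j\in I$, and $H'_j\cap X=\emptyset$ for $j\in K(H)\setminus I$. So no $H'_j$ contains $D$.

Let $Q$ be the intersection of $H$ with at most $q$ members of $\F$. We show by induction on $|I'|$, for $I'\subseteq I$, that $Q$ has a point whose entries on $I'$ are in $X$. For $|I'|\leq r$ this holds because $Q$ and $H$ have the same profile. Otherwise take distinct $j_1,\ldots,j_r\in I'$, and points of $Q$ that work for $I'\setminus\{j_1\},\ldots,I'\setminus\{j_r\}$. Applying the absorbing operation gives a point that works for $I'$. Taking $I'=I$, we see that $H'$ is $q$-good.

(Case 2: $D$ is absorption-free and has a projective subset $X$.) A term operation with two co-ordinates closing $X$ would witness that $X$ absorbs $D$. Hence each term operation $t$ of $\A$ has exactly one such co-ordinate $\xi(t)$. If $i$ closes $X$ for $t$, then $\pi(i)$ closes $X$ for $t^\pi$. So $\xi$ is a selector of $\A$. By hypothesis there is a binary term operation $t$ with $t(X,D)\subseteq X$ and $t(G,F)\subseteq F$ for all $F\in\F$.

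Without stabilising, choose a maximal $I\subseteq K(H)$ and define $H'$ as in (\ref{eq:restrict}). Again no $H'_j$ contains $D$. Fix $x\in H'$. Given at most $q$ members of $\F$, take a point $y\in H$ in all of them. Then $t(x,y)$ lies in all of them and in $H'$. So $H'$ is $q$-good.

(Case 3: $D$ is absorption-free and has no projective subset.) Let $E=D/\theta$, where $\theta$ is a maximal proper congruence. Then $E$ is simple. It is absorption-free, since preimages of absorbing subuniverses absorb, and it inherits a transitive operation from Lemma~\ref{lem:transitive}. Let the profile of $H$ consist of $K(H)$ and the image of $H$ in $E^{K(H)}$. This image is subdirect, so by Lemma~\ref{lem:powers} it has size $|E|^d$ for some $d\leq n$. Each change of profile decreases $(|K(H)|,d)$ lexicographically, so there are fewer than $(n+1)^2$ changes.

Stabilise $H$, pick $x\in H$, and put
\[ H':=\{y\in H: y_j\mathrel{\theta}x_j\text{ for all } j\in K(H)\}. \]
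This is a subuniverse by idempotency, and no $H'_j$ contains $D$. The intersection of $H$ with at most $q$ members of $\F$ has the same image as $H$ in $E^{K(H)}$, so it meets $H'$. Thus $H'$ is $q$-good, and the Claim is proved.
\end{proof}

\end{document}
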